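\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Birationality bounds of optimal order\\
for klt varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

Let $X$ be a complex projective $n$-fold with klt singularities and ample
canonical class. Hacon, M\textsuperscript{c}Kernan and Xu proved that
$|mK_X|$ is birational once $m$ exceeds a bound depending on $n$ alone
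\cite{HMXbir, HMXacc}. Let $s_n$ be the least integer such that every
$m\geq s_n$ works, and let $v_n$ be the least possible volume $K_X^n$.
Then $v_n\geq s_n^{-n}$. Their proof, like the earlier proofs for smooth
varieties of general type \cite{HM, Takayama, Tsuji}, gives no numerical
value. Explicit results exist in low dimensions, such as Bombieri's bound
for smooth surfaces \cite{Bombieri}, Chen's for smooth 3-folds \cite{Chen},
and Alexeev and Mori's volume bound for log surfaces \cite{AM}. We know of no
published explicit bound that is valid in all dimensions, even for smooth
varieties of general type.

Totaro and Wang asked for the optimal values of $s_n$ and $v_n$, and they showed
by examples that $s_n$ grows at least doubly exponentially \cite{TW}.
Their benchmark is a pair found by Koll\'ar \cite[Introduction]{HMXbir}.
Call a projective pair $(X,B)$ {\it standard }if every coefficient of $B$ is
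$1$ or $1-1/k$ for a positive integer $k$, and {\it of general type }if
$K_X+B$ is big. Let $c_0=2$, $c_{i+1}=c_i(c_i-1)+1$ be Sylvester's sequence.
For general hyperplanes $H_i$, the standard pair
$$\bigg(\P^n,\ \sum_{i=0}^{n+1}\Big(1-\frac{1}{c_i}\Big)H_i\bigg)$$
has volume $(c_{n+2}-1)^{-n}$. Koll\'ar's conjecture is that no log canonical
(lc) standard pair of general type has smaller volume. Totaro and Wang
constructed klt varieties, with no boundary, whose volumes have the same
logarithm asymptotically. Totaro later improved these examples \cite{Totaro}.

We prove that these examples have the correct order of growth.
For a $\Q$-divisor $D$, the linear system $|D|$ means $|\lfloor D\rfloor|$.

\begin{theorem}
\label{main}
Let $(X,B)$ be an lc standard pair of general type and dimension $n\geq 1$.
Then $|m(K_X+B)|$ is birational for every integer
$$m\geq 42^{2^{n+1}}.$$
In particular,
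$$\vol(K_X+B)\geq 42^{-n2^{n+1}}\geq (c_{n+2}-1)^{-4n}.$$
\end{theorem}

Thus Koll\'ar's conjecture holds up to a fourth power in every dimension.
Together with \cite[Theorem 0.1]{TW}, this determines the logarithms
of both constants to within a factor of about 4.

\begin{corollary}
\label{order}
As $n$ goes to infinity,
$$(1-o(1))\log c_{n+2}\ \leq\ \frac{1}{n}\log\frac{1}{v_n}\ \leq\ \log s_n
\ \leq\ 4\log c_{n+2}.$$
In particular, $s_n=2^{\Theta(2^n)}$ and $v_n=2^{-\Theta(n2^n)}$.
\end{corollary}

Theorem \ref{main} applies to smooth $n$-folds of general type as well.
There Esser, Totaro and Wang have examples which require $m$ of size
roughly $2^{2^{n/2}}$ \cite{ETW}, and so the optimal bound in the smooth case
is also doubly exponential.

For pairs we can say more: one real number governs both constants,
and the elementary inequality between them is asymptotically sharp.
Define $\overline{s}_n$ and $\overline{v}_n$ like $s_n$ and $v_n$,
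but allowing all lc standard pairs of general type and dimension $n$. Let
$\theta_0=\lim 2^{-n}\log_2c_{n+2}\doteq 2.70$.

\begin{theorem}
\label{limit}
There is a real number $\theta$ with $\theta_0\leq\theta<4\theta_0$ such that
$$\log_2\overline{s}_n\sim\theta\, 2^n\quad\text{and}\quad
\log_2(1/\overline{v}_n)\sim\theta\, n2^n.$$
\end{theorem}

Koll\'ar's conjecture would give $\theta=\theta_0$. Although it concerns only
volumes, it would therefore imply that $\log s_n\sim\log c_{n+2}$. We do not
prove that $\theta=\theta_0$, and we do not treat the Fano problem of \cite{TW}.

The proof is independent of the boundedness theorems quoted above. It takes place
on the cone defined by the log canonical ring, which has dimension $n+1$
and carries a natural volume form. We estimate the volume in two ways, in terms
of the Seshadri constant $\epsilon$ of the compactified cone. A logarithmic Gauss
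map gives a lower bound of order $\epsilon^n$ (section \ref{conesect}).
Induction on dimension gives an upper bound of order $\epsilon^{n+1}$, multiplied
by the constants from all lower dimensions, each taken once
(sections \ref{subsect} and \ref{mainsect}). Comparing the two yields a recursive
inequality of the same shape as Sylvester's identity $c_n=c_0\cdots c_{n-1}+1$.

Several tools come from elsewhere. Differentiating sections at a very general
point, and looking for a component of the base locus that persists as the order
of vanishing increases, is the method of Ein, K\"uchle and Lazarsfeld \cite{EKL}.
We use it through Ambro and Ito's successive minima \cite{AI}, which also build on
work of Nakamaye. Applying subadjunction to lc centers through a general point is
the basic step in \cite{HM, Takayama, Tsuji, HMXbir, HMXacc}. These two tools are
also combined in recent work on nonvanishing, surveyed in \cite{Survey}.
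The logarithmic Gauss map was studied by Kapranov \cite{Kapranov}.

\section{Background on pairs and Seshadri constants}
\label{background}

We work over $\C$ and follow \cite{KM} for singularities of pairs. For a
projective pair $(X,B)$, fix a canonical divisor $K_X$, and write the log canonical
ring as
$$R(X,B)=\bigoplus_{m\geq 0}R_m,\qquad
R_m=\{gz^m: g\in\C(X),\ \dv g+m(K_X+B)\geq 0\},$$
where $z$ is a variable. If $(X,B)$ is klt of general type, it has a log
canonical model by \cite{BCHM}. That model is klt, its log canonical divisor is
ample, and it has the same ring. It is standard if $(X,B)$ is. We will use
the identity
\begin{equation}
\label{round}
\lceil (m-1)(1-1/k)\rceil=\lfloor m(1-1/k)\rfloor
\end{equation}
for positive integers $m$ and $k$.

The {\it Seshadri constant }$\epsilon(H,y)$ of a nef $\Q$-Cartier divisor $H$
at a smooth point $y$ is the infimum of $H\cdot C/\mult_yC$ over the curves $C$
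through $y$. In dimension $r$, we have $H^r\geq\epsilon(H,y)^r$
\cite[section 5.1]{Laz}. The following lemma is well known.

\begin{lemma}
\label{jets}
Let $W$ be a smooth projective $r$-fold, and let $H$ be a nef and big $\Q$-divisor
with simple normal crossing (snc) support. Let $y,y'$ be distinct points outside
that support. If $\epsilon(H,y)>r+1$, then $K_W+\lceil H\rceil$ generates 1-jets
at $y$. If $\epsilon(H,y)$ and $\epsilon(H,y')$ exceed $2r$, then it separates
$y$ and $y'$.
\end{lemma}

\begin{proof}
Blow up $y$, or both points, with exceptional divisors $E,E'$. The divisor
$H-(r+1)E$, or $H-rE-rE'$, is nef and big. Apply Kawamata-Viehweg vanishing.
\end{proof}

Now let $H$ be a semiample and big $\Q$-Cartier divisor on a normal projective
$r$-fold $P$, and let $y$ be a very general point. For $t\geq 0$, let $Z(t)$ be the
common zero set of all sections of Cartier multiples $qH$ that vanish to order
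greater than $qt$ at $y$. These closed sets increase with $t$. For each $t$,
a single $q$ suffices to cut out $Z(t)$. The {\it successive minima }of $H$ are
$$t_j=\inf\{t:\dim_yZ(t)\geq j\},\qquad 1\leq j\leq r.$$
(Our $t_j$ is called $\epsilon_{r+1-j}$ in \cite{AI}.) We need the following
results from \cite[Theorem 0.3 and sections 2--3]{AI}. Part (3) is a form of the
differentiation lemma \cite[Proposition 2.3]{EKL}.

\begin{theorem}
\label{minima}
(1) The numbers $t_j$ do not depend on the very general point $y$, and
$t_1=\epsilon(H,y)>0$.

(2) We have $H^r\leq r!\,t_1\cdots t_r$.

(3) Let $F$ be an irreducible component of $Z(t)$ through $y$. A section of $qH$
that vanishes to order at least $q(t+\lambda)$ at $y$ vanishes to order at least
$q\lambda$ along $F$.
\end{theorem}

Finally, we need a form of subadjunction that keeps track of a reduced boundary.

\begin{lemma}
\label{subadj}
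Let $P$ be a normal projective variety, $D$ a reduced divisor, and $\Gamma$
an effective $\Q$-divisor with $K_P+D+\Gamma$ $\Q$-Cartier. Let $F\not\subset D$ be
an irreducible component of the non-klt locus of $(P,D+\Gamma)$, and suppose that
the pair is lc at the generic point of $F$. Let $\nu\colon F^{\nu}\to F$ be the
normalization, and let $\Delta_F$ be the sum of the prime divisors of $F^{\nu}$
that map into $D$. Then, for every ample $\Q$-divisor $A$ on $P$, there is
an effective $\Q$-divisor $G$ with
$$\nu^*(K_P+D+\Gamma+A)\sim_{\Q}K_{F^{\nu}}+\Delta_F+G.$$
\end{lemma}

\begin{proof}
Take a log resolution $\mu\colon U\to P$ and write
$K_U+\Theta=\mu^*(K_P+D+\Gamma)$. Let $N$ be the union of the components of
$\Theta$ with coefficient at least 1. Let $E_i$ be those with image $F$, and let
$f_i\colon E_i\to F^{\nu}$ be the induced maps. The image of any other component
of $N$ does not contain $F$.

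By Fujino and Hashizume \cite[Theorem 1.2 and Definition 1.3]{FH},
$$\nu^*(K_P+D+\Gamma)\sim_{\Q}K_{F^{\nu}}+B_F+M_F,$$
where $B_F\geq 0$ and $M_F$ is the push-forward of a nef $\Q$-divisor from a
birational model. Moreover, the coefficient of a prime divisor $T$ in $B_F$ is at
least $1-\alpha_i$ for each $i$, where $\alpha_i$ is the lc threshold of $f_i^*T$
with respect to $(E_i,(\Theta-E_i)|_{E_i})$ over the generic point of $T$.
The divisor $M_F+\nu^*A$ is $\Q$-linearly equivalent to an effective one. So it
suffices to show, for each component $T$ of $\Delta_F$, that some
$\alpha_i$ is at most zero.

Consider the components $V$ of the intersections $E_i\cap E'$, where $E'$ is
another component of $N$. If $f_i(V)=T$ for one of them, then $\alpha_i\leq 0$.
Suppose this never happens, and let $x$ be a general point of $T$. Then every
$V$ that meets $f_i^{-1}(x)$ dominates $F^{\nu}$. For such a $V$, we have
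$E'=E_j$ for some $j$, and $f_i=f_j$ on $V$. It follows that
$\bigcup_if_i^{-1}(x)$ is open and closed in $N\cap\mu^{-1}(\nu(x))$, and that it
misses the strict transform of $D$. But that strict transform lies in $N$
and meets $\mu^{-1}(\nu(x))$. This contradicts the connectedness theorem
\cite[Theorem 5.48]{KM}.
\end{proof}

\section{The canonical cone and its Gauss map}
\label{conesect}

In this section, $(X,B)$ is a klt standard pair of dimension $n\geq 1$ with
$L=K_X+B$ ample. Write $K_X=\dv\alpha$ for a rational $n$-form $\alpha$, and put
$R=R(X,B)$ and $r=n+1$.

We recall the usual compactification of the cone over $X$; compare
\cite[section 9.3]{Kollar}. Choose $q$ with $qL$ Cartier. The $\P^1$-bundle
$\P(O\oplus O(qL))$ over $X$ has function field $\C(X)(z^q)$. Let
$p\colon P\to X$ be its normalization in $\C(X)(z)$. Then $P$ is a normal
projective $r$-fold with two disjoint $\Q$-Cartier sections $X_0$ and
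$X_{\infty}$, and
$$\dv z=p^*L+X_0-X_{\infty}.$$
Let $T$ be a prime divisor on $X$ with local equation $u$, whose coefficient in $L$
is $a/k$ in lowest terms. Exactly one prime divisor of $P$ lies over $T$. It is
given by the monomial valuation with $\ord u=k$ and $\ord z=a$.

Put
$$D=X_0+X_{\infty},\qquad H=X_{\infty}.$$
The divisor $H$ is semiample and big, and $H^r=L^n$. The regular functions on
$P-D$ of degree $m>0$ in $z$ are the elements of $R_m$. They have poles only along
$X_{\infty}$. Define
$$\sigma=1/\epsilon(H,y)$$
for a very general point $y$ of $P$. Since $H$ has degree 1 on a general fiber of
$p$, we have $\sigma\geq 1$.

Because $B$ has standard coefficients, the description of the divisors of $P$ shows
that $\dv(\alpha\wedge dz/z)+D=p^*L$. Thus $(P,D)$ is a crepant finite cover of the
$\P^1$-bundle, with boundary the two sections plus the pullback of $B$. So $(P,D)$
is lc, and it is klt outside $D$ \cite[Proposition 5.20]{KM}. The $r$-form
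$$\omega=\alpha\wedge\frac{dz}{z^2}$$
has degree $-1$ in $z$, and
$$\dv\omega+D=X_{\infty}-X_0.$$
It follows that for every dominant, generically finite morphism $\rho$ from a
smooth variety to $P$,
\begin{equation}
\label{form}
\dv(\rho^*\omega)+\rho^{-1}(D)\geq\rho^*(X_{\infty}-X_0),
\end{equation}
where $\rho^{-1}(D)$ is taken reduced. Along divisors that map into $D$, this is
log canonicity. Along any other divisor, the order of $\rho^*\omega$ is an integer
greater than $-1$.

\begin{lemma}
\label{functions}
The ring $R$ contains $r$ algebraically independent homogeneous elements of degree
at most $(n+2)\sigma+1$.
\end{lemma}

\begin{proof}
Let $k=\lfloor(r+1)\sigma\rfloor+1$. Apply Lemma \ref{jets} to the pullback of $kH$
to a log resolution, and push forward. We find that the sections of
$K_P+kH=kX_{\infty}-2X_0$ generate 1-jets at a very general point. These sections
lie in $R_2\oplus\cdots\oplus R_k$. So their homogeneous components generate a
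field of transcendence degree $r$.
\end{proof}

These elements may have different degrees. Raising them to powers to equalize the
degrees would be far too costly. The next result shows that it is enough to add
the degrees.

\begin{theorem}
\label{gauss}
Let $h_1,\ldots,h_r$ be algebraically independent homogeneous elements of $R$,
and let
$$d=2(1+\deg h_1+\cdots+\deg h_r).$$
Then $|dL|$ defines a generically finite map. Consequently $L^n\geq d^{-n}$, and
$|mL|$ is birational for all $m\geq 2nd+2$.
\end{theorem}

For Koll\'ar's pair, $R=\C[x_0,\ldots,x_{n+1}]/(\sum x_i^{c_i})$ with
$\deg x_i=(c_{n+2}-1)/c_i$. Taking $h_i=x_i$ gives $d=c_{n+2}-1$, and so the
volume bound is an equality in that case.

\begin{proof}
For homogeneous elements $g_1,\ldots,g_r$ of $R$, let
$$\Jac(g_1,\ldots,g_r)=(dg_1\wedge\cdots\wedge dg_r)/\omega.$$
This function is regular on $P-D$, where $\omega$ has no zeros. So it is an element
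of $R$ of degree $1+\sum\deg g_i$. Let $h_0=\Jac(h_1,\ldots,h_r)$, which is nonzero
of degree $d/2$. The elements
$$\xi_i=h_i\Jac(h_0,\ldots,\widehat{h_i},\ldots,h_r)
=\frac{h_0\cdots h_r}{\omega}\bigwedge_{j\neq i}\frac{dh_j}{h_j},
\qquad 0\leq i\leq r,$$
all lie in $R_d$. We will show that they define a generically finite map on $X$.

Let $V$ be the closure of the image of the rational map $h=(h_0,\ldots,h_r)$ from
$P$ to the torus $(G_m)^{r+1}$, with coordinates $x_0,\ldots,x_r$. Then $V$ is an
irreducible hypersurface, and $h$ is generically finite. The logarithmic Gauss map
$V\dashrightarrow\P^r$ takes a smooth point to its tangent hyperplane, translated
to the identity. Up to signs, its composition with $h$ is $[\xi_0:\cdots:\xi_r]$.
So it suffices to show that the dimension $e$ of its general fibers is at most 1.

First, $V$ is invariant under a subtorus of dimension $e$. Indeed, in the local
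coordinates $\log x_i$, our map records the direction of the tangent hyperplane to
an analytic hypersurface in $\C^{r+1}$. Along a connected fiber the affine
tangent hyperplane itself is constant. By the linearity of the general fibers of
the classical Gauss map \cite[section 2]{GH}, the general fibers are locally
affine-linear in these coordinates. The closure of a component of a general fiber
is therefore preserved by an $e$-dimensional family of translations, and so it is a
coset of a subtorus. There are only countably many subtori. Hence one of them
occurs for a Zariski dense set of points, and it preserves $V$.

Suppose that $e\geq 2$. Then this subtorus has a primitive cocharacter
$\zeta=(\zeta_0,\ldots,\zeta_r)\in\Z^{r+1}$ with
$\zeta_0=\zeta_1+\cdots+\zeta_r$. The form $\omega$ is the pullback of the form
$$\omega_V=\frac{dx_1\wedge\cdots\wedge dx_r}{x_0}$$
on $V$, and $\omega_V$ is invariant under $\zeta$. Use $\zeta$ to write
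$V\cong G_m\times V'$, with coordinate $w$ on the first factor. Then
$\omega_V=(dw/w)\wedge\beta$ for a rational form $\beta$ on $V'$. So $\omega_V$ has
a simple pole along both of the divisors $w=0$ and $w=\infty$. The orders of $x_i$
along these divisors are $\zeta_i$ and $-\zeta_i$, and so some $x_i$ has a pole
along one of them.

Extend that valuation to $\C(P)$. We obtain a prime divisor over $P$ along which
$\omega$ has a simple pole and $h_i$ has a pole. The pole of $h_i$ forces this
divisor to map into $X_{\infty}$. Then (\ref{form}) says that $\omega$ has no pole
along it, a contradiction. So $|dL|$ is generically finite.

Let $x$ be a general point of $X$. For each curve $C$ through $x$, some member of
$|dL|$ passes through $x$ and does not contain $C$. Hence $\epsilon(L,x)\geq 1/d$,
and $L^n\geq d^{-n}$. If $m-1>2nd$, apply Lemma \ref{jets} to the pullback of
$(m-1)L$ to a log resolution. This shows that $K_X+\lceil(m-1)L\rceil$ separates
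any two points of a dense open set. By (\ref{round}), that divisor is
$\lfloor mL\rfloor$.
\end{proof}

By Lemma \ref{functions}, we can take
$d\leq 2(n+2)((n+1)\sigma+1)\leq 2(n+2)^2\sigma$. This gives the first of our two
volume estimates:
\begin{equation}
\label{lower}
L^n\geq\frac{1}{(2(n+2)^2\sigma)^n}.
\end{equation}

\section{Lc centers through a very general point of the cone}
\label{subsect}

The quantity that we bound by induction is the following.

\begin{definition}
Let $b_n$ be the least integer $b\geq 2$ with this property: for every klt standard
pair $(X,B)$ of general type and dimension $k\leq n$, the ring $R(X,B)$ contains
$k+1$ algebraically independent homogeneous elements of degree at most $b$.
Put $b_n=\infty$ if there is no such integer.
\end{definition}

Thus $b_0=2$ and $b_0\leq b_1\leq\cdots$. By squaring any elements of degree 1, we
can always arrange that the degrees are at least 2.

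Keep the notation of section \ref{conesect}. The point of the next result is that a
$k$-dimensional center is controlled by $b_{k-1}$, rather than $b_k$.

\begin{theorem}
\label{center}
Let $F\subset P$ be a subvariety of dimension $k$ through a very general point,
where $1\leq k\leq n$ and $b_{k-1}<\infty$. Let $\Gamma\sim_{\Q}\gamma H$ be an
effective $\Q$-divisor. Suppose that $F$ is an irreducible component of the non-klt
locus of $(P,D+\Gamma)$, and that this pair is lc at the generic point of $F$.
Then, for a very general point $y'$ of $F$,
$$\epsilon(H|_F,y')\geq\frac{1}{(1+\gamma)b_{k-1}}.$$
\end{theorem}

The drop in dimension comes from restricting to a divisor at infinity, as follows.

\begin{lemma}
\label{lift}
Let $W$ be a smooth projective variety of dimension $k\geq 1$, with
$b_{k-1}<\infty$. Let $\Delta$ be a reduced snc divisor with $K_W+\Delta$ big. Let
$N$ be a big effective $\Q$-divisor supported on $\Delta$, and let $\omega_W$ be a
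nonzero rational $k$-form with no pole along any component of $N$. Then there are
integers $2\leq m_i\leq b_{k-1}$ and forms $\eta_i\in H^0(W,m_i(K_W+\Delta))$, for
$1\leq i\leq k$, such that the functions $\eta_i/\omega_W^{m_i}$ are algebraically
independent.
\end{lemma}

\begin{proof}
Choose an ample $\Q$-divisor $A_0$ such that $M=K_W+\Delta-A_0$ is big. We claim
that some component $S$ of $N$ has arbitrarily small coefficient in effective
$\Q$-divisors $\Q$-linearly equivalent to $M$. Otherwise, all such divisors contain
$\delta N$ for some fixed $\delta>0$, and so $\vol(M-\delta N)=\vol(M)$. Since $N$
is big, that contradicts the log concavity of volume \cite[Theorem 11.4.9]{Laz}.

Let $\Delta_1=S+(1-1/l)(\Delta-S)$ for a large integer $l$. By absorbing small
multiples of $S$ and $\Delta-S$ into $A_0$, we can write
$$K_W+\Delta_1\sim_{\Q}A+E,$$
with $A$ ample, $E$ effective, and $S$ not contained in $E$. The pair
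$(W,\Delta_1)$ is plt. For $0<\delta'\ll\delta\ll 1$, we have
$$(1+\delta)(K_W+\Delta_1)\sim_{\Q}
K_W+(\Delta_1+\delta E-\delta'S)+(\delta A+\delta'S),$$
where the first bracket on the right is a klt boundary and the second is ample.
So $(W,\Delta_1)$ has a log canonical model $(W',\Delta')$, by \cite{BCHM}. The
divisor $S$ is not contracted, because it is not contained in $E$. Let $S'$ be its
image. Discrepancies do not decrease in passing to the log canonical model, and so
$(W',\Delta')$ is a plt standard pair. By adjunction, $S'$ is normal and
$$(K_{W'}+\Delta')|_{S'}=K_{S'}+B',$$
where $(S',B')$ is a klt standard pair \cite[Corollary 3.45 and section 4.1]{Kollar}.
Here we take $K_{W'}=\dv\beta$ for a rational $k$-form $\beta$ with a simple pole
along $S'$, and $K_{S'}$ is the divisor of its residue. The divisor
$L'=K_{W'}+\Delta'$ is ample. So $R(S',B')$ contains algebraically independent
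elements $\overline{g}_iz^{m_i}$ for $1\leq i\leq k$, with $2\leq m_i\leq b_{k-1}$.

These elements lift to $R(W',\Delta')$. Indeed, let $\mu\colon U\to W'$ be a log
resolution on which $\mu^*L'$ and the strict transform $S_U$ of $S'$ together have
snc support. For $m\geq 2$, Kawamata-Viehweg vanishing gives a surjection
$$H^0\big(U,K_U+S_U+\lceil(m-1)\mu^*L'\rceil\big)\to
H^0\big(S_U,K_{S_U}+\lceil(m-1)\mu^*L'|_{S_U}\rceil\big).$$
The target contains $H^0(S',\lfloor m(K_{S'}+B')\rfloor)$, since $(S',B')$ is klt.
The source is contained in $H^0(W',\lfloor mL'\rfloor)$, by (\ref{round}). Let $g_i$
be a lift of $\overline{g}_i$. Then $\eta_i=g_i\beta^{m_i}$ is a section of
$\lfloor m_i(K_W+\Delta_1)\rfloor$, and hence of $m_i(K_W+\Delta)$.

The function $\beta/\omega_W$ has a pole along $S$. So its leading term $\tau$, in
the graded ring of the valuation $\ord_S$, is transcendental over $\C(S)$. The
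leading terms of the functions $\eta_i/\omega_W^{m_i}$ are
$\overline{g}_i\tau^{m_i}$. These are algebraically independent, and therefore so
are the functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
The first step is to restrict $\omega$ to $F$. The subvarieties of $P$ not
contained in $D$ fall into countably many families over smooth bases, each with a
simultaneous resolution in which the reduced preimage of $D$ is a relative snc
divisor. For each family, the map from the resolved total space to $P$ is smooth
over a dense open subset of $P$ (whose preimage may be empty). A very general point
lies in all of these open sets. So the map $\rho$ for the family containing $F$ is
smooth at a general point of the resolution $W$ of $F$. After cutting down the base
to dimension $r-k$, we can assume that $\rho$ is \'etale there.

Divide $\rho^*\omega$ by a local volume form on the base and restrict to $W$. This
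gives a nonzero rational $k$-form $\omega_W$. Let $\Delta$ be the reduced preimage
of $D$ in $W$. Restricting (\ref{form}) to $W$ shows that
\begin{equation}
\label{formW}
\dv\omega_W+\Delta\geq(X_{\infty}-X_0)|_W.
\end{equation}

Let $\nu\colon F^{\nu}\to F$ and $\Delta_F$ be as in Lemma \ref{subadj}. We claim
that there are forms $\eta_i\in H^0(F^{\nu},m_i(K_{F^{\nu}}+\Delta_F))$, with
$2\leq m_i\leq b_{k-1}$, such that the $k$ functions
$$\varphi_i=\eta_i/\omega_W^{m_i}$$
are algebraically independent. There are two cases.

Suppose first that $F\to p(F)$ is generically finite. Then $p^*L|_W$ is big. Since
$X_{\infty}-X_0\sim_{\Q}p^*L$, the divisor $N=X_{\infty}|_W$ is big, and so is
$K_W+\Delta$ by (\ref{formW}). Also by (\ref{formW}), the form $\omega_W$ has no
pole along any component of $N$. The claim follows from Lemma \ref{lift}, by pushing
forward to $F^{\nu}$.

Otherwise, $F$ is the union of the fibers of $p$ over a subvariety $Z\subset X$ of
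dimension $k-1$. Since $Z$ contains a very general point, the generic fiber of
$F\to Z$ is $\P^1$ with coordinate $z$. On that fiber, (\ref{formW}) allows
$\omega_W$ only a double pole at $z=0$. So $\omega_W=\alpha_Z\wedge dz/z^2$ for a
rational $(k-1)$-form $\alpha_Z$ on $Z$. Let $Z'$ be a resolution of $Z$ on which
$L|_{Z'}=\sum(a_T/k_T)T$ has snc support, with the coefficients in lowest terms.
Put $K_{Z'}=\dv\alpha_Z$ and $B_{Z'}=\sum(1-1/k_T)T$.

Construct $F'\to Z'$ from $L|_{Z'}$ just as $P\to X$ was constructed from $L$.
There is a birational morphism $F'\to F^{\nu}$. The prime divisor of $F'$ over a
prime divisor $T\subset Z'$ does not map into $D$. So $\omega_W$, being regular on
the smooth variety $W-\Delta$, has no pole along it. That is,
$$k_T(\ord_T\alpha_Z+1)-1-a_T\geq 0.$$
This says that $K_{Z'}+B_{Z'}\geq L|_{Z'}$. Hence $(Z',B_{Z'})$ is a klt standard
pair of general type. Choose $k$ algebraically independent elements $g_iz^{m_i}$ of
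its log canonical ring, with $2\leq m_i\leq b_{k-1}$. The forms
$\eta_i=g_i(\alpha_Z\wedge dz/z)^{m_i}$ on $F'$ have poles only along the two
sections, and those poles have order $m_i$. So they are sections of
$m_i(K_{F^{\nu}}+\Delta_F)$. Since $\varphi_i=g_iz^{m_i}$, the claim is proved.

It remains to bound the poles of the functions $\varphi_i$. Take
$K_{F^{\nu}}=\dv\omega_W$. Let $A$ be an ample $\Q$-divisor on $P$, let $G$ be as in
Lemma \ref{subadj}, and put
$$E=K_{F^{\nu}}+\Delta_F+\nu^*X_0+G.$$
This divisor is effective by (\ref{formW}). Since $K_P+D\sim H-X_0$, we have
$$E\sim_{\Q}\nu^*((1+\gamma)H+A).$$
By the claim, $\dv\varphi_i+b_{k-1}E\geq 0$ for each $i$.

Let $y'$ be a smooth point of $F$ outside $E$ at which
$(\varphi_1,\ldots,\varphi_k)$ is \'etale, and let $C\subset F$ be a curve through
$y'$. Some $\varphi_i$ is nonconstant on $C$. The effective $\Q$-Cartier divisor
$\dv(\varphi_i-\varphi_i(y'))+b_{k-1}E$ has multiplicity at least 1 at $y'$ and does
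not contain the strict transform of $C$. Therefore
$$b_{k-1}((1+\gamma)H+A)\cdot C\geq\mult_{y'}C.$$
For very general $y'$, this holds with $A/j$ in place of $A$ for every positive
integer $j$. Letting $j$ go to infinity proves the theorem.
\end{proof}

\section{A recursion of Sylvester type}
\label{mainsect}

We now prove the second volume estimate. Note that the exponent of $\sigma$ is one
more than in (\ref{lower}).

\begin{theorem}
\label{upper}
Let $(X,B)$ be a klt standard pair of dimension $n\geq 1$ with $L=K_X+B$ ample, and
define $\sigma$ as in section \ref{conesect}. If $\sigma\geq 2b_{n-1}$, then
$$L^n\leq\frac{n!\,(2n+1)!\;b_0b_1\cdots b_{n-1}}{\sigma^{n+1}}.$$
\end{theorem}

\begin{proof}
Consider the loci $Z(t)$ and the successive minima $t_j$ of $H$ at a very general
point $y$ of $P$. We have $t_1=1/\sigma$. For $1\leq k\leq n$, let
$$\Lambda_k=2(r-k)b_{k-1}/\sigma.$$

\begin{lemma}
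\label{persist}
Let $F$ be an irreducible component of both $Z(t)$ and $Z(t+\lambda)$ that contains
$y$ and has dimension $k$, where $1\leq k\leq n$. Then $\lambda\leq\Lambda_k$.
\end{lemma}

\begin{proof}
Suppose that $\lambda>\Lambda_k$. In particular, $\lambda>t_1$. Choose $q$ so that
the linear system $\mathfrak{d}\subset|qH|$ of divisors with multiplicity greater
than $q(t+\lambda)$ at $y$ has base locus $Z(t+\lambda)$. By Theorem
\ref{minima}(3), every member of $\mathfrak{d}$ has multiplicity at least $q\lambda$
along $F$. The variety $P$ is smooth at the generic point of $F$. So the lc
threshold $c$ of the base ideal at that point is at most $(r-k)/(q\lambda)$. Let
$\Gamma$ be $c$ times the average of a large number of general members of
$\mathfrak{d}$. Then the hypotheses of Theorem \ref{center} hold, with
$\gamma=cq\leq(r-k)/\lambda$.

Let $y'$ be a very general point of $F$. Since $F$ contains $y$, the point $y'$ is
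also very general in $P$, and so $\epsilon(H,y')=t_1<\lambda$. A curve $C$ with
$H\cdot C<\lambda\mult_{y'}C$ is contained in every member of $\mathfrak{d}$. It
therefore lies in $F$, which is the only component of the base locus through $y'$.
It follows that $\epsilon(H|_F,y')=t_1=1/\sigma$. By Theorem \ref{center},
$$\sigma\leq b_{k-1}+\frac{(r-k)b_{k-1}}{\lambda}
<\frac{\sigma}{2}+\frac{\sigma}{2},$$
a contradiction.
\end{proof}

We return to the proof of Theorem \ref{upper}. Fix $1\leq j\leq n$ and $\delta>0$.
The locus $Z(t_1+\delta)$ has a component of positive dimension through $y$. If
its dimension $k$ is at most $j$, increase the parameter by $\Lambda_k+\delta$. By
Lemma \ref{persist}, it is now contained in a component of larger dimension. Repeat
this until the dimension exceeds $j$. Each value of $k$ occurs at most once.
Letting $\delta$ go to zero, we get
$$t_{j+1}\leq t_1+\Lambda_1+\cdots+\Lambda_j
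\leq\frac{1+j(2r-j-1)b_{j-1}}{\sigma}\leq\frac{j(2r-j)b_{j-1}}{\sigma}.$$
By Theorem \ref{minima}(2),
$$L^n=H^r\leq\frac{r!}{\sigma^r}\prod_{j=1}^nj(2r-j)b_{j-1}
=\frac{n!\,(2n+1)!\;b_0\cdots b_{n-1}}{\sigma^{n+1}},$$
as we want.
\end{proof}

\begin{corollary}
\label{recursion}
Every $b_n$ is finite. For $n\geq 1$,
$$b_n\leq C_n\,b_0b_1\cdots b_{n-1},\quad\text{where}\quad
C_n=(n+3)\,n!\,(2n+1)!\,\big(2(n+2)^2\big)^n.$$
\end{corollary}

\begin{proof}
By induction, $b_{n-1}$ is finite. It suffices to consider a klt standard pair of
dimension $n$. We can assume that $K_X+B$ is ample, by passing to the log canonical
model. If $\sigma\geq 2b_{n-1}$, then (\ref{lower}) and Theorem \ref{upper} give
$$\sigma\leq n!\,(2n+1)!\,\big(2(n+2)^2\big)^n\,b_0\cdots b_{n-1}.$$
This is clearly also true if $\sigma<2b_{n-1}$. Lemma \ref{functions} supplies $n+1$
algebraically independent homogeneous elements of degree at most $(n+3)\sigma$.
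\end{proof}

To obtain the constant in Theorem \ref{main}, we handle curves directly.

\begin{lemma}
\label{curves}
We have $b_1\leq 14$.
\end{lemma}

\begin{proof}
If the curve has positive genus, then $\dim R_4\geq 2$ by Riemann-Roch. On $\P^1$,
describe a boundary $\sum(1-1/k_i)p_i$ by the list of the $k_i$. Decreasing the
boundary makes the ring smaller. So we need only consider the minimal lists of
general type:
$$(2,2,2,2,2),\quad(2,2,2,3),\quad(3,3,4),\quad(2,4,5),\quad(2,3,7).$$
In the first two cases, $R_2$ and $R_6$ respectively have dimension 2. In the other
three, take the pairs of degrees $(3,8)$, $(4,10)$ and $(6,14)$. For each of these
degrees $m$, the divisor $\lfloor mL\rfloor$ has degree zero. So $R_m$ has a nonzero
element whose associated $\Q$-divisor is the fractional part of $mL$. The two
fractional parts are nonzero and have disjoint supports. Hence the two elements are
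algebraically independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a log resolution of $(X,B)$, with boundary the strict transform of $B$ plus the
reduced exceptional divisor. Replace each coefficient 1 by $1-1/l$, for a large
integer $l$. This gives a klt standard pair of general type whose ring is contained
in $R(X,B)$. Passing to its log canonical model, we can assume that $(X,B)$ is klt
and $K_X+B$ is ample. Theorem \ref{gauss} applies with $d\leq 2((n+1)b_n+1)$. So
$|m(K_X+B)|$ is birational for all $m\geq 4(n+1)^2b_n$. That is,
\begin{equation}
\label{sb}
\overline{s}_n\leq 4(n+1)^2b_n.
\end{equation}

Next, we check that
$$\log_2C_n\leq n^2+10n-3\qquad\text{for }n\geq 2.$$
We have $C_2=1228800<2^{21}$, $C_3<2.3\times 10^{10}<2^{36}$, and
$C_4<1.7\times 10^{15}<2^{53}$. Since $(1+1/(n+2))^{2n}<8$, we also have
$$C_{n+1}/C_n<32(n+1)^2(n+3)(n+4)(2n+3)<2^{2n+11}\qquad\text{for }n\geq 4.$$
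(For $n=4$, the last inequality reads $492800<524288$. After that, the polynomial
grows by a factor less than 4 at each step.) The bound on $C_n$ follows by induction.

Let $p_n=\log_2(b_0\cdots b_n)$ and $Q(n)=n^2+14n+23$. Then
$2Q(n-1)-Q(n)=n^2+10n-3$. So Corollary \ref{recursion} gives
\begin{equation}
\label{monotone}
\frac{p_n+Q(n)}{2^n}\leq\frac{p_{n-1}+Q(n-1)}{2^{n-1}}\qquad\text{for }n\geq 2.
\end{equation}
By Lemma \ref{curves}, the first term of this sequence is at most
$(\log_228+38)/2<21.41$. Therefore, for $n\geq 2$,
$$\log_2b_n\leq p_{n-1}+n^2+10n-3<10.705\cdot 2^n-2n-13.$$
The resulting bound on $b_n$ also holds for $n=1$, by Lemma \ref{curves}.
Since $4(n+1)^2<2^{2n+13}$ and $2\log_242>10.78$, inequality (\ref{sb}) gives
$$\overline{s}_n<2^{10.705\cdot 2^n}<42^{2^{n+1}}.$$

If $|m(K_X+B)|$ is birational, then $\vol(K_X+B)\geq m^{-n}$. This proves the first
volume bound. Finally, $c_3-1=42$ and $c_{i+1}-1\geq(c_i-1)^2$. So
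$c_{n+2}-1\geq 42^{2^{n-1}}$, which proves the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{order}]
The first inequality is \cite[Theorem 0.1]{TW}, the second is $v_n\geq s_n^{-n}$,
and the third is Theorem \ref{main}. The last statement follows because
$\log_2c_{n+2}\sim\theta_02^n$.
\end{proof}

\section{The growth rate of the optimal constants}

The recursion loses only a factor $C_n$ at each step, which is negligible on a
doubly exponential scale. That is enough to force the limits in Theorem \ref{limit}
to exist.

\begin{proof}[Proof of Theorem \ref{limit}]
By (\ref{monotone}), the positive sequence $(p_n+Q(n))/2^n$ is nonincreasing. Call
its limit $2\theta$. Then $\theta<10.705<2\log_242\leq 4\theta_0$. Also,
$$p_n=(2\theta+o(1))2^n\quad\text{and}\quad
\log_2b_n=p_n-p_{n-1}=(\theta+o(1))2^n.$$
Koll\'ar's pair and (\ref{sb}) give
\begin{equation}
\label{chain}
c_{n+2}-1\leq\overline{v}_n^{\,-1/n}\leq\overline{s}_n\leq 4(n+1)^2b_n.
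\end{equation}
So $\theta\geq\theta_0>0$. It follows that $b_n>2(n+3)b_{n-1}$ for all large $n$.

For such $n$, there is a klt standard pair $(X,B)$ of dimension $n$, with $K_X+B$
ample, whose ring does not contain $n+1$ algebraically independent homogeneous
elements of degree less than $b_n$. By Lemma \ref{functions}, this pair has
$\sigma\geq b_n/(n+3)>2b_{n-1}$. So Theorem \ref{upper} applies, and
\begin{align*}
\log_2(1/\overline{v}_n)&\geq(n+1)\log_2b_n-p_{n-1}-O(n\log n)\\
&=(\theta+o(1))\,n2^n.
\end{align*}
Together with (\ref{chain}), this proves both asymptotic formulas.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} V.~Alexeev and S.~Mori. Bounding singular surfaces of general type.
{\it Algebra, arithmetic and geometry with applications}, 143--174. Springer (2004).

\bibitem{AI} F.~Ambro and A.~Ito. Successive minima of line bundles.
{\it Adv.\ Math.\ }{\bf 365} (2020), 107045. arXiv:1901.09341

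\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~M\textsuperscript{c}Kernan.
Existence of minimal models for varieties of log general type.
{\it J.\ Amer.\ Math.\ Soc.\ }{\bf 23} (2010), 405--468.

\bibitem{Bombieri} E.~Bombieri. Canonical models of surfaces of general type.
{\it Publ.\ Math.\ IH\'ES }{\bf 42} (1973), 171--219.

\bibitem{Chen} M.~Chen. On minimal 3-folds of general type with maximal
pluricanonical section index. {\it Asian J.\ Math.\ }{\bf 22} (2018), 257--268.

\bibitem{EKL} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld. Local positivity of ample
line bundles. {\it J.\ Diff.\ Geom.\ }{\bf 42} (1995), 193--219.

\bibitem{ETW} L.~Esser, B.~Totaro, and C.~Wang. Varieties of general type with
doubly exponential asymptotics. arXiv:2109.13383

\bibitem{FH} O.~Fujino and K.~Hashizume. Adjunction and inversion of adjunction.
{\it Nagoya Math.\ J.\ }{\bf 249} (2023), 119--147. arXiv:2105.14531

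\bibitem{GH} P.~Griffiths and J.~Harris. Algebraic geometry and local differential
geometry. {\it Ann.\ Sci.\ ENS }{\bf 12} (1979), 355--452.

\bibitem{HM} C.~Hacon and J.~M\textsuperscript{c}Kernan. Boundedness of
pluricanonical maps of varieties of general type.
{\it Invent.\ Math.\ }{\bf 166} (2006), 1--25.

\bibitem{HMXbir} C.~Hacon, J.~M\textsuperscript{c}Kernan, and C.~Xu. On the
birational automorphisms of varieties of general type.
{\it Ann.\ Math.\ }{\bf 177} (2013), 1077--1111.

\bibitem{HMXacc} C.~Hacon, J.~M\textsuperscript{c}Kernan, and C.~Xu. ACC for log
canonical thresholds. {\it Ann.\ Math.\ }{\bf 180} (2014), 523--571.

\bibitem{Survey} Jet estimates and canonical non-vanishing -- a survey.
arXiv:2612.21064

\bibitem{Kapranov} M.~Kapranov. A characterization of $A$-discriminantal
hypersurfaces in terms of the logarithmic Gauss map.
{\it Math.\ Ann.\ }{\bf 290} (1991), 277--285.

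\bibitem{Kollar} J.~Koll\'ar. {\it Singularities of the minimal model program.}
Cambridge (2013).

\bibitem{KM} J.~Koll\'ar and S.~Mori. {\it Birational geometry of algebraic
varieties.} Cambridge (1998).

\bibitem{Laz} R.~Lazarsfeld. {\it Positivity in algebraic geometry I, II.}
Springer (2004).

\bibitem{Takayama} S.~Takayama. Pluricanonical systems on algebraic varieties of
general type. {\it Invent.\ Math.\ }{\bf 165} (2006), 551--587.

\bibitem{Totaro} B.~Totaro. Klt varieties of conjecturally minimal volume.
arXiv:2210.11354

\bibitem{TW} B.~Totaro and C.~Wang. Klt varieties of general type with small
volume. arXiv:2104.12200

\bibitem{Tsuji} H.~Tsuji. Pluricanonical systems of projective varieties of general
type II. {\it Osaka J.\ Math.\ }{\bf 44} (2007), 723--764.

\end{thebibliography}
\end{document}
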